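\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Commanding malnormal subgroups of special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

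\begin{abstract}
Let $G$ be a virtually compact special group and let $P_1,\dots,P_n$ be an almost malnormal collection of convex subgroups. We show that any sufficiently deep finite index normal subgroups of the $P_i$ are induced by one finite index normal subgroup of $G$. This proves a conjecture of Shepherd. We deduce it by showing that a finite index subgroup of $G$ has a relatively hyperbolic compact special quotient in which the given subgroups are peripheral. When $G$ is special, we also obtain arbitrarily deep Dehn fillings along the $P_i$ which are virtually compact special. No hyperbolicity is assumed. The proofs extend Huang's collapse of tori in branched complexes to all special cube complexes, by means of a connected intersection theorem which holds at every point of a regular cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview}
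To build a finite cover of a graph of spaces, one needs finite covers of the vertex spaces whose restrictions to the edge spaces are prescribed. Shepherd \cite{shepherd} gave this property a name. A group $G$ \emph{commands} subgroups $P_1,\dots,P_n$ if there are finite index subgroups $\dot P_i\le P_i$ such that, for all finite index normal subgroups $P'_i\lhd P_i$ contained in $\dot P_i$, some finite index normal subgroup $G'\lhd G$ satisfies $G'\cap P_i=P'_i$ for every $i$.

In this paper a \emph{virtually special group} is a group $G$ with a geometric action on a $CAT(0)$ cube complex, such that a finite index subgroup acts freely with special quotient \cite{HW08}. A subgroup is \emph{convex} if it acts cocompactly on a convex subcomplex. A collection $P_1,\dots,P_n$ is \emph{almost malnormal} if $gP_ig^{-1}\cap P_j$ is finite unless $i=j$ and $g\in P_i$. Our subject is the following.

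\begin{conj}[Shepherd \cite{shepherd}]\label{conjecture}
A virtually special group commands each of its almost malnormal collections of convex subgroups.
\end{conj}

Commanding was known in the following cases.
\begin{itemize}
\item $G$ is free and the $P_i$ are cyclic. This is Wise's omnipotence theorem \cite{wise00}.
\item $G$ is hyperbolic. This follows from Wise's malnormal special quotient theorem \cite{wise21,AGM}, see \cite{shepherd}.
\item $G$ is hyperbolic relative to the $P_i$. This follows from Einstein's relative version of that theorem \cite{einstein}, see \cite{shepherd}.
\item $G$ is any virtually special group and the $P_i$ are cyclic \cite{shepherd}.
\end{itemize}
Shepherd also proved weaker forms of the conjecture, using retractions which control $P_i$ independently of $P_j$ for $i\ne j$. What remains is the interaction between different conjugates of a single $P_i$. One cannot remove it by retracting onto one conjugate and killing the others. Already for the boundary of a once-punctured torus this is impossible, because the boundary curves of any finite cover sum to zero in homology.

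Most tools for building such covers need hyperbolicity, at least of the vertex groups \cite{HW12,stature}. A recent exception is Li's theorem on doubles \cite{li}. An earlier one is Huang's work \cite{huang} on groups quasi-isometric to right-angled Artin groups, from which we take our strategy. Huang starts with a complex blown up along its pattern of tori \cite{HK} and collapses the tori. The result is a special cube complex with hyperbolic fundamental group, whose finite covers can be pulled back. We carry this out for an arbitrary compact special cube complex. The tori are replaced by all product regions which are not carried by the $P_i$.

\subsection{Main results}

\begin{thm}\label{main}
Conjecture \ref{conjecture} is true.
\end{thm}

The following application is of the kind anticipated in \cite{shepherd}. The cubulations of adjacent vertex groups are not required to be compatible.

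\begin{cor}\label{graph of groups}
Consider a finite graph of virtually special groups. Suppose that in each vertex group the incident edge groups form an almost malnormal collection of convex subgroups. Then its fundamental group is residually finite.
\end{cor}

We reduce Theorem \ref{main} to the relatively hyperbolic case by the next result.

\begin{thm}\label{relatively hyperbolic quotient}
Let $G$ be virtually special and let $P_1,\dots,P_n$ be an almost malnormal collection of infinite convex subgroups. There are a torsion free finite index subgroup $G_0\le G$ and an epimorphism $G_0\to\bar G$ such that
\begin{enumerate}
\item $\bar G$ is the fundamental group of a compact special cube complex;
\item each subgroup $G_0\cap gP_ig^{-1}$ injects into $\bar G$;
\item $\bar G$ is hyperbolic relative to the images of these subgroups, taken once for each double coset $G_0gP_i$.
\end{enumerate}
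In particular, $\bar G$ is hyperbolic if all the $P_i$ are.
\end{thm}

If we collapse the $P_i$ instead of the product regions, we obtain a special quotient theorem without hyperbolicity.

\begin{thm}\label{special quotient}
Let $G$ be the fundamental group of a compact special cube complex, and let $P_1,\dots,P_n$ be a malnormal collection of convex subgroups. Every finite index subgroup of $G$ contains a finite index normal subgroup $G_0\lhd G$ such that
\[
G/\ncl{P_1\cap G_0,\dots,P_n\cap G_0}
\]
is virtually compact special.
\end{thm}

For example, let $w$ be an element of a right-angled Artin group $G$ which generates its own centralizer. Then $\langle w\rangle$ is malnormal and convex, so $G/\ncl{w^m}$ is virtually compact special for infinitely many $m$.

\begin{remark}
Wise's theorem for hyperbolic groups applies to all sufficiently deep fillings. Theorem \ref{special quotient} gives only a cofinal set of fillings, and we do not prove the stronger statement. Theorem \ref{main} does apply to all sufficiently deep subgroups.
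\end{remark}

The collapsed complexes are non-positively curved and special because of the following.

\begin{thm}\label{connected}
Let $X$ be a compact special cube complex and let $Y_1,\dots,Y_n\to X$ be local isometries from compact connected complexes. Any finite cover of $X$ is covered by a finite regular cover of $X$ in which all elevations of the $Y_i$ are embedded, and any pairwise intersecting elevations have non-empty connected intersection.
\end{thm}

For the elevations through a base point, in a cover which need not be regular, connectedness is due to Haglund and Wise \cite{HW12} in the hyperbolic case and to Shepherd \cite{shepherd} in general. For graphs, connectedness at all points is the combinatorial core of the solution of the $F$-inverse cover problem by Auinger, Bitterlich and Otto \cite{ABO}; see also \cite{otto}.

\subsection{Sketch of proof and organization of the paper}
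Section \ref{sec_prelim} fixes notation and states the results we quote. Let $X$ be a special cube complex whose edges are labelled by the vertices of a graph $\Ga$. Then $\pi_1X$ is a convex subgroup of the right-angled Coxeter group $W$ of $\Ga$.

\textit{Step 1:} A virtually free group has finite quotients in which every short cycle of cosets of given subgroups lifts to a cycle (Section \ref{sec_chains}). This uses hyperbolic Dehn filling, as in work of Groves and Manning \cite{GM23}.

\textit{Step 2:} We construct finite quotients of $W$ in which given convex subsets intersect as they do in $W$ (Section \ref{sec_good}). We add one generator at a time. The new generator centralizes the subgroup along which it is attached, so there are no covers to match. Once the old generators generate a finite group, we have a virtually free group, and Step 1 applies. This proves Theorem \ref{connected}.

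\textit{Step 3:} Add edges to $\Ga$ to get a graph $\Delta$. In the cover from Step 2 we blow up, and then collapse, all connected subcomplexes whose labels form a clique of $\Delta$. The result is special (Section \ref{sec_collapse}).

\textit{Step 4:} By first refining the labelling, we can choose $\Delta$ so that the collapse kills only the subgroups we intend to kill (Section \ref{sec_labels}). This proves Theorem \ref{special quotient}.

\textit{Step 5:} Our control of cycles of length four shows that the collapse creates no new flats and no new parallel subcomplexes. A criterion of Genevois then gives relative hyperbolicity, and Theorem \ref{main} follows (Section \ref{sec_relhyp}).

\section{Preliminaries}\label{sec_prelim}

\subsection{Right-angled Coxeter groups and labelled complexes}
Let $\Ga$ be a finite simplicial graph, identified with its vertex set. For $\La\subset\Ga$, let $\lk(\La)$ be the set of vertices adjacent to all vertices of $\La$. Thus $\lk(\emptyset)=\Ga$, and $\lk(\La)$ is disjoint from $\La$.

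Let $W$ be the right-angled Coxeter group of $\Ga$ and let $W_\La=\langle\La\rangle$. We regard $W$ as the vertex set of its Davis complex, and identify convex subcomplexes with their vertex sets. A \emph{coset of type $\La$} is a set $xW_\La$. Cosets are convex. If $B\subset\lk(E)$, then $W_{E\cup B}=W_E\times W_B$, and every convex subset of it is a product.

We use the standard description of the bridge between two convex sets, see \cite[Section 2]{CFI}.

\begin{lem}\label{bridge}
Let $Y,Y'\subset W$ be convex, and let $y\in Y$ and $y'\in Y'$ be at minimal distance. Let $E$ be the set of generators in a reduced word for $y^{-1}y'$, and put
\[
\Pi=\{w\in W_{\lk(E)}\mid yw\in Y,\ y'w\in Y'\}.
\]
The hyperplanes crossing both $Y$ and $Y'$ are those crossing the convex set $y\Pi$.
\end{lem}

\begin{definition}
A \emph{$\Ga$-labelled complex} is a connected non-positively curved cube complex $X$ without loop edges, whose edges are labelled by vertices of $\Ga$ so that
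\begin{enumerate}
\item opposite edges of a square have the same label;
\item distinct edges at a vertex have distinct labels, and they span a square exactly when their labels are adjacent.
\end{enumerate}
Let $X_\La$ be the union of all vertices and all cubes with labels in $\La$. A connected component of $X_\La$ is a \emph{$\La$-component}, or a component \emph{of type $\La$}. Not every label in $\La$ has to occur in it.
\end{definition}

Reading labels embeds $\pi_1X$ in $W$, and embeds $\tilde X$ equivariantly as a convex subset of $W$. The components of $\tilde X$ are its non-empty intersections with cosets.

A cube complex is \emph{directly special} if its hyperplanes are two-sided and embedded, and neither self-osculate nor inter-osculate. Such a complex is labelled by its hyperplanes, with $\Ga$ the crossing graph. The cubical subdivision of a special complex is directly special, and so is any cover of a directly special complex \cite[Section 2]{shepherd}.

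\subsection{Convex subgroups}
Suppose a group acts freely on a set with finitely many orbits. A \emph{family} is an invariant collection of non-empty subsets such that each point lies in finitely many members. There are then finitely many orbits of pairs $(Y,y)$ with $Y$ a member and $y\in Y$. So there are finitely many orbits of members, and $\stab(Y)$ has finitely many orbits in $Y$.

\begin{thm}[\cite{shepherd}]\label{separability}
In a virtually special group, a product of at most three convex subgroups is closed in the profinite topology.
\end{thm}

\begin{thm}[\cite{genevois}]\label{criterion}
Let $G$ be the fundamental group of a compact special cube complex, and let $\mathcal P$ be a finite malnormal collection of convex subgroups. If every abelian subgroup which is not virtually cyclic is conjugate into a member of $\mathcal P$, then $G$ is hyperbolic relative to $\mathcal P$.
\end{thm}

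\subsection{Dehn filling}
Let $G$ be virtually special and hyperbolic relative to $P_1,\dots,P_n$. For all sufficiently deep finite index $P_i'\lhd P_i$, the group $G/\ncl{P'_1,\dots,P_n'}$ is virtually special \cite[Theorem 2]{einstein}, hence residually finite. Moreover each $P_i/P'_i$ injects into it \cite{osin}. This gives the following, as observed in \cite{shepherd}.

\begin{thm}\label{relative commanding}
If a virtually special group is hyperbolic relative to $P_1,\dots,P_n$, then it commands them.
\end{thm}

The next statement collects the malnormal special quotient theorem \cite{wise21,AGM}, the height reduction theorem \cite[Appendix]{agol}, and the Greendlinger lemma for fillings \cite[Appendix]{agol}, \cite[Section 6]{GM23}. The height of a quasiconvex subgroup is a non-negative integer, and it is zero exactly for finite subgroups.

\begin{thm}\label{filling}
Let $G$ be hyperbolic and virtually special, and let $H\le G$ be infinite and quasiconvex. Then $G$ is hyperbolic relative to quasiconvex subgroups $M_1,\dots,M_k$ with the following property, where $d$ is the metric of the cusped space. For every $L$ and every finite index $G_0\lhd G$, there are finite index subgroups $K_i\lhd M_i$ contained in $G_0$ such that, with $K=\ncl{K_1,\dots,K_k}$,
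\begin{enumerate}
\item $G/K$ is hyperbolic and virtually special, and the image of $H$ is quasiconvex of smaller height;
\item if $gM_ig^{-1}\cap H$ is infinite, then $gK_ig^{-1}\le H$;
\item for $1\neq\kappa\in K$, a geodesic from $1$ to $\kappa$ reaches depth $L$ in the horoball over some $gM_i$, and $d(1,m\kappa)<d(1,\kappa)$ for some $m\in gK_ig^{-1}$.
\end{enumerate}
\end{thm}

\section{Closing chains in virtually free groups}\label{sec_chains}
Fix subgroups $H_1,\dots,H_r$ of a group $G$, and a finite set $S\subset G$ containing $1$. We say that $K\lhd G$ is \emph{closing} if, whenever
\[
s_0h_1s_1\cdots h_\ell s_\ell\in K\qquad(\ell\le4,\ s_j\in S,\ h_j\in H_{i_j}),
\]
there are $h'_j\in h_j(K\cap H_{i_j})$ with $s_0h'_1s_1\cdots h'_\ell s_\ell=1$. The shortening argument below is the one used in \cite[Section 6]{GM23}.

\begin{prop}\label{closing}
Let $G$ be finitely generated and virtually free, and let the $H_i$ be finitely generated. Then every finite index $G_0\lhd G$ contains a closing subgroup of finite index.
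\end{prop}

\begin{proof}
In the free product of $G$ with the free group on $t_1,t'_1,\dots,t_r,t'_r$, let $H$ be generated by all $t_iH_it_i^{-1}$ and $t'_iH_it_i'^{-1}$. By normal forms, $H_i=t_i^{-1}Ht_i\cap t_i'^{-1}Ht'_i$. We can pull $G_0$ back under the retraction onto $G$, and a closing subgroup of the free product meets $G$ in a closing subgroup. So it suffices to prove the conclusion under these assumptions: $G$ is hyperbolic and virtually special, $H$ is quasiconvex, and each $H_i$ is an intersection of two conjugates of $H$. We add these conjugates to the list of the $H_i$.

We induct on the height of $H$. If $H$ is finite, there are finitely many products to consider, and residual finiteness suffices. Otherwise take $K$ from Theorem \ref{filling} with $L$ large. We claim that $K$ is closing.

Given a product $\kappa=s_0h_1\cdots h_\ell s_\ell\in K$, vary the $h_j$ in their cosets to minimize $d(1,\kappa)$. Suppose $\kappa\neq1$, and take $gM_i$ and $m$ from Theorem \ref{filling} (3). The partial products are the vertices of a geodesic polygon with at most ten sides. This polygon is uniformly thin, and the sides given by the $s_j$ have bounded length. So some side $[x,xh_j]$ reaches depth $L-c$ in the same horoball, where $c$ does not depend on $K$.

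Since $H_{i_j}$ is quasiconvex, geodesics with endpoints in $xH_{i_j}$ have uniformly bounded depth in those horoballs whose stabilizers meet $xH_{i_j}x^{-1}$ in a finite group. For large $L$, it follows that $gM_ig^{-1}\cap xH_{i_j}x^{-1}$ is infinite. Applying Theorem \ref{filling} (2) to the two conjugates of $H$ gives $x^{-1}mx\in K\cap H_{i_j}$. Replacing $h_j$ by $(x^{-1}mx)h_j$ replaces $\kappa$ by $m\kappa$. This contradicts minimality and proves the claim.

By the case $\ell=2$ of the claim, the image of each $H_i$ in $G/K$ is the intersection of the images of its two conjugates of $H$. By induction $G_0/K$ contains a finite index subgroup which is closing for the images of the $H_i$ and of $S$. Its preimage in $G$ is closing: first correct a product so that it lies in $K$, and then apply the claim.
\end{proof}

For a family of subsets of $G$, a \emph{chain of length $\ell$} is a sequence $x_0,Y_1,x_1,\dots,Y_\ell,x_\ell$ of points and members with $x_{j-1},x_j\in Y_j$.

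\begin{cor}\label{chains}
Let $G$ be finitely generated and virtually free, and consider a family of subsets of $G$ with finitely generated stabilizers. Every finite index subgroup of $G$ contains a finite index $K\lhd G$ with the following property. For each chain of length $\ell\le4$ with $x_\ell\in Kx_0$, there is a chain $x'_0,Y'_1,\dots,Y'_\ell,x'_\ell$ with $x'_0=x'_\ell=x_0$, $x'_j\in Kx_j$ and $Y'_j\in KY_j$.
\end{cor}

\begin{proof}
Choose orbit representatives $Z_i=H_iV_i$, where $H_i=\stab(Z_i)$ and $V_i$ is finite. In a chain we can write $Y_j=x_{j-1}v_j^{-1}Z_{i_j}$ and $x_j=x_{j-1}v_j^{-1}h_jv'_j$, with $v_j,v'_j\in V_{i_j}$ and $h_j\in H_{i_j}$. Then $x_0^{-1}x_\ell$ is a product as above, for a fixed finite set $S$. Take $K$ from Proposition \ref{closing}, and define the new chain by the same formulas with $h'_j$ in place of $h_j$.
\end{proof}

\section{Quotients with connected intersections}\label{sec_good}

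\subsection{Good subgroups}
Fix a family $\Y$ of convex subsets of $W$ which contains all cosets and is closed under non-empty intersections. Any family of convex subsets can be enlarged to such a family. For $Y\in\Y$, the set of $g$ with $gY\cap Y\ne\emptyset$ is a finite union of double cosets of $\stab(Y)$. By Theorem \ref{separability}, every sufficiently deep finite index normal subgroup $N_0\le[W,W]$ of $W$ therefore satisfies
\begin{equation}\label{embedding}
\nu\in N_0,\quad Y\in\Y,\quad \nu Y\cap Y\ne\emptyset\quad\Longrightarrow\quad\nu Y=Y.
\end{equation}
Fix such an $N_0$.

Let $N\lhd W$ be contained in $N_0$, possibly with infinite index. Put $Q=W/N$ and denote images by bars. A \emph{block} is the image of a member of $\Y$. Cosets of the subgroups $Q_\La=\bar W_\La$ are blocks. Their types are well defined because $N\le[W,W]$.

\begin{definition}\label{good}
The subgroup $N$ is \emph{good} if the following hold.
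\begin{enumerate}
\item[(G1)] If $Y,Y'\in\Y$ intersect, then $\bar Y\cap\bar Y'=\overline{Y\cap Y'}$.
\item[(G2)] Any three pairwise intersecting blocks have a common point.
\item[(G3)] Let $C,C'\subset Q$ be cosets of types $\La,\La'$. Then there are a set $E\subset\Ga$ and a coset $R$ of type $E\cup(\La\cap\La'\cap\lk(E))$ such that
\begin{enumerate}
\item[(a)] every block meeting $C$ and $C'$ contains points $x\in C\cap R$ and $x'\in C'$ with $x^{-1}x'\in Q_E$;
\item[(b)] the type of every coset meeting $C$ and $C'$ contains $E$.
\end{enumerate}
\end{enumerate}
We call $(E,R)$ a \emph{bridge} from $C$ to $C'$.
\end{definition}

Condition (G1) implies that a non-empty intersection of blocks is a block. So (G2) extends by induction to any finite number of blocks. It also implies that two cosets which meet do so in a coset whose type is the intersection of their types. In particular, if $B\subset\lk(E)$ then $Q_{E\cup B}=Q_E\times Q_B$, and every block meets a coset of this type in a product set.

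For $\La\subset\Ga$, we define good subgroups of $W_\La$ using $N_0\cap W_\La$ and the members of $\Y$ contained in $W_\La$. If $N$ is good, then so is $N\cap W_\La$. For (G3), note that a bridge between two cosets in $Q_\La$ has $E\subset\La$ by (b), and hence $R\subset Q_\La$.

\begin{lem}\label{product}
Suppose $z\in\Ga$ is adjacent to all other vertices, and put $W'=W_{\Ga\setminus\{z\}}$. A good subgroup of $W'$ is good in $W=W'\times\langle z\rangle$.
\end{lem}

\begin{proof}
Members of $\Y$ are products $Y\times I$ with $Y\subset W'$ a member and $I\subset\langle z\rangle$. So (G1) and (G2) can be checked in each factor. Let $(E,R)$ be a bridge from $C$ to $C'$ in the quotient of $W'$. A bridge from $C\times I$ to $C'\times I'$ is given by $(E,R\times(I\cap I'))$ if $I\cap I'\neq\emptyset$, and by $(E\cup\{z\},R\times\langle z\rangle)$ otherwise.
\end{proof}

\subsection{Amalgams}
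Suppose $\Ga=\Ga_1\cup\Ga_2$ and $\Ga_0=\Ga_1\cap\Ga_2$, and no edge joins $\Ga_1\setminus\Ga_0$ to $\Ga_2\setminus\Ga_0$. Then $W=W_{\Ga_1}*_{W_{\Ga_0}}W_{\Ga_2}$.

\begin{prop}\label{amalgam}
Let $N_i\lhd W_{\Ga_i}$ be good for $i=1,2$, with $N_1\cap W_{\Ga_0}=N_2\cap W_{\Ga_0}$. Then $N=\ncl{N_1,N_2}$ is good in $W$.
\end{prop}

\begin{proof}
We have $N\le N_0$, $N\cap W_{\Ga_i}=N_i$ and $Q=Q_{\Ga_1}*_{Q_{\Ga_0}}Q_{\Ga_2}$. Let $T$ be the Bass--Serre tree. Its vertices are the cosets of types $\Ga_1,\Ga_2$, and its edges are the cosets of type $\Ga_0$. The vertices and edges which meet a block $U$ form a subtree $T(U)$, since members of $\Y$ are connected.

\emph{Intersections with vertices.} Let $Y\in\Y$, and let $o\subset W$ be a coset of type $\Ga_1$ or $\Ga_2$ which meets $Y$. We claim that
\begin{equation}\label{trace}
\bar Y\cap\bar o=\overline{Y\cap o}.
\end{equation}
The cosets in $W$ of types $\Ga_0,\Ga_1,\Ga_2$ which meet $Y$ form a tree. Its quotient by $N\cap\stab(Y)$ maps to $T$, and we show that this map is locally injective. Let $e,e'\subset o$ be cosets of type $\Ga_0$ which meet $Y$, with $\bar e=\bar e'$. By (G1) in the vertex group,
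\[
\overline{Y\cap e}=\overline{Y\cap o}\cap\bar e=\overline{Y\cap e'}.
\]
So some $\nu\in N$ takes a point of $Y\cap e$ to a point of $Y\cap e'$. Then $\nu e=e'$, and $\nu Y=Y$ by (\ref{embedding}). A locally injective map from a connected graph to a tree is injective. Thus every coset with image $\bar o$ which meets $Y$ is a translate of $o$ by $N\cap\stab(Y)$. This proves (\ref{trace}).

\emph{Proof of (G1).} Suppose $Y\cap Y'\neq\emptyset$, and let $o$ meet $Y\cap Y'$. By (\ref{trace}) and (G1) in the vertex group, $\bar Y\cap\bar Y'\cap\bar o=\overline{Y\cap Y'\cap o}$. By (G2) in the vertex group, every edge at $\bar o$ which meets both $\bar Y$ and $\bar Y'$ meets this set. As $T(\bar Y)\cap T(\bar Y')$ is connected, we obtain
\begin{equation}\label{subtrees}
T(\overline{Y\cap Y'})=T(\bar Y)\cap T(\bar Y').
\end{equation}
The two sides of (G1) agree in each vertex of this tree, so they are equal.

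\emph{Proof of (G2).} The subtrees of three pairwise intersecting blocks have a common vertex. By (\ref{subtrees}) the blocks intersect pairwise within that vertex, and (G2) in the vertex group applies.

\emph{Proof of (G3).} We induct on the distance between $T(C)$ and $T(C')$. From now on $o$ and $e$ denote vertices and edges of $T$.

Suppose first that $T_0=T(C)\cap T(C')$ is non-empty. For each vertex $o$ of $T_0$, take a bridge $(E_o,R_o)$ from $C\cap o$ to $C'\cap o$ inside $o$. Let $e$ be an edge of $T_0$ with endpoints $o,o'$. Applying (a) and (b) in $o$ to the coset $e$, we find a coset of type $E_o$ in $e\cap R_o$ which meets $C$ and $C'$. Applying them in $o'$ to this coset gives $E_{o'}\subset E_o$ and $R_o\cap R_{o'}\ne\emptyset$. By symmetry and connectedness, all the $E_o$ equal one set $E$, and all the $R_o$ lie in one coset $R$ of type $E\cup(\La\cap\La'\cap\lk(E))$. If a block $U$ meets $C$ and $C'$, then $T(U)$ contains a vertex $o$ of $T_0$. By (\ref{subtrees}), $U\cap o$ meets $C$ and $C'$. So (a) and (b) follow from the same statements in $o$.

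Now suppose $T(C)$ and $T(C')$ are disjoint. Let $o$ and $e$ be the first vertex and the first edge of the shortest path from $T(C)$ to $T(C')$. By induction there is a bridge $(E_1,R_1)$ from $e$ to $C'$. The type of $R_1$ is $E_1\cup B_1$, where $B_1=\Ga_0\cap\La'\cap\lk(E_1)$. Inside $o$, take a bridge $(E_0,R_0)$ from $C\cap o$ to the coset $e\cap R_1$. Put $E=E_0\cup E_1$. The type of $R_0$ is contained in
\[
E_0\cup\big(\La\cap(E_1\cup B_1)\cap\lk(E_0)\big)\subset E\cup(\La\cap\La'\cap\lk(E)).
\]
Let $R$ be the coset of the latter type which contains $R_0$.

Let $U$ be a block meeting $C$ and $C'$. It meets $e$, so it contains points $x_1\in e\cap R_1$ and $x_1a\in C'$ with $a\in Q_{E_1}$. By (\ref{subtrees}) it also meets $C\cap o$. So it contains points $x\in C\cap R_0$ and $x_2\in e\cap R_1$ with $x^{-1}x_2\in Q_{E_0}$. Write $x_2=x_1a'b$ with $a'\in Q_{E_1}$ and $b\in Q_{B_1}$, and put $x'=x_1ab$. Then $x'\in U$ because $U\cap R_1$ is a product, and $x'\in C'$ because $B_1\subset\La'$. Also $x_2^{-1}x'\in Q_{E_1}$, so $x^{-1}x'\in Q_E$. This proves (a). If $U$ is a coset, then its type contains $E_1$ and $E_0$, which proves (b).
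\end{proof}

\subsection{Construction of the finite quotient}

\begin{thm}\label{good exists}
There is a good subgroup of finite index in $W$.
\end{thm}

\begin{proof}
We induct on $|\Ga|$, the case $\Ga=\emptyset$ being trivial. Choose $z\in\Ga$, and put $\Ga_1=\Ga\setminus\{z\}$ and $\Ga_2=\lk(z)\cup\{z\}$. Let $N_1$ be good of finite index in $W_{\Ga_1}$. Then $N_2=N_1\cap W_{\lk(z)}$ is good in $W_{\Ga_2}$ by Lemma \ref{product}. By Proposition \ref{amalgam}, $N'=\ncl{N_1,N_2}$ is good in $W$.

The group $Q'=W/N'$ is an amalgam of finite groups, so it is virtually free. Its blocks form a family. They are connected, so their stabilizers are finitely generated. Take $K\le N_0/N'$ from Corollary \ref{chains}, and let $N$ be its preimage in $W$. Then every closed chain of at most four blocks in $Q=W/N$ is the image of a closed chain in $Q'$, and cosets can be lifted to cosets. We check that $N$ is good.

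For (G1), let $U,U'$ be blocks of $Q'$ containing a point $x$. A point in both of their images is represented by some $y\in U\cap\kappa U'$ with $\kappa\in K$. Close the chain $x,U,y,\kappa U',\kappa x$. The two blocks of the new chain contain $x$, so they are $U$ and $U'$ by (\ref{embedding}).  Hence $U\cap U'$ contains a point of $Ky$. Together with (G1) in $Q'$, this gives (G1) in $Q$. For (G2), lift a closed chain of length three.

For (G3), choose a coset $F$ which meets $C$ and $C'$ and whose type $E$ has least cardinality. Let $R$ be the coset of type $E\cup(\La\cap\La'\cap\lk(E))$ containing $F$. Given a block $U$ meeting $C$ and $C'$, lift the cycle $C,F,C',U$ to a cycle $\hat C,\hat F,\hat C',\hat U$ in $Q'$. Let $(\hat E,\hat R)$ be a bridge from $\hat C$ to $\hat C'$. We have $\hat E\subset E$ by (b). By (a), a coset of type $\hat E$ meets $\hat C$ and $\hat C'$, so $\hat E=E$ by minimality. Since $\hat R$ meets $\hat F$, its image is $R$. Thus (a) and (b) for $U$ follow from the same statements for $\hat U$.
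\end{proof}

\begin{proof}[Proof of Theorem \ref{connected}]
After subdividing, $X$ is a labelled complex. So $G=\pi_1X\le W$ and $\tilde X\subset W$. Let $\Y$ contain $\tilde X$ and lifts $\tilde Y_i\subset\tilde X$ of the universal covers of the $Y_i$. By Theorem \ref{separability} we can choose $N_0$ so that $N_0\cap\stab_W(\tilde X)$ lies in the subgroup of $G$ defining the given cover, and $N_0\cap\stab_W(\tilde Y_i)\le\pi_1Y_i$.

Let $N$ be good of finite index, and put $X_0=\tilde X/(N\cap G)$. By (\ref{embedding}), the vertex set of $X_0$ is the image of $\tilde X$ in $W/N$, the elevations of the $Y_i$ are embedded, and their vertex sets are blocks. Pairwise intersecting elevations have a common vertex by (G2). Lift them through a common vertex of $\tilde X$. By (G1), the vertices of their intersection are the images of the vertices of the intersection of the lifts. The latter is convex, so the intersection is connected.
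\end{proof}

\section{The collapsed complex}\label{sec_collapse}
Let $\Delta$ be a graph obtained from $\Ga$ by adding edges. From now on a \emph{clique} is a clique of $\Delta$, possibly empty, while $\lk$ always refers to $\Ga$.

\subsection{Blowing up and collapsing}
Let $X$ be a compact $\Ga$-labelled complex in which any pairwise intersecting components have non-empty connected intersection.

\begin{definition}
The vertices of the \emph{collapsed complex} $\D(X)$ are the pairs $(\La,C)$, where $\La$ is a clique and $C$ is a $\La$-component. For cliques $\La_1\subset\La_2$ and a $\La_1$-component $C_1$ there is a cube, whose vertices are the pairs $(\La,C)$ with $\La_1\subset\La\subset\La_2$ and $C_1\subset C$.
\end{definition}

This plays the role of the quotient of the building in \cite[Section 5]{huang}. The same cubical structure appears in the Deligne complex of an Artin group of FC type \cite{CD}.

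\begin{prop}\label{collapse}
The complex $\D(X)$ is compact, non-positively curved and special. Its fundamental group is the quotient of $\pi_1X$ by the normal closure of the fundamental groups of all components whose type is a clique.

If $Y\subset X$ is a $\La_Y$-component, and $\D(Y)$ is formed using the cliques in $\La_Y$, then $\D(Y)$ is locally convex in $\D(X)$.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the cube complex with a cube $[\La_1,\La_2]$ for each pair of nested cliques. Consider the blow-up
\[
\mathcal B=\bigcup_{\La_1\subset\La_2}X_{\La_1}\times[\La_1,\La_2]\subset X\times\mathcal K.
\]
The labels of a cube of $X$ form a clique $\La$. Over the interior of this cube, the fibre of $\mathcal B\to X$ is the union of all $[\La,\La_2]$, which is contractible. So $\mathcal B\to X$ is a homotopy equivalence. We obtain $\D(X)$ from $\mathcal B$ by collapsing each connected component of each fibre of $\mathcal B\to\mathcal K$ to a point. Van Kampen's theorem now gives the fundamental group.

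At a vertex $(\La,C)$ there is an \emph{upward} edge with label $v$ for each clique $\La\sqcup\{v\}$. There is a \emph{downward} edge with label $v\in\La$ for each $(\La\setminus\{v\})$-component in $C$. The link is the join of its upward and downward parts. The upward part is a link in the flag complex of $\Delta$, so it is flag. Downward edges with distinct labels span one simplex for each connected component of the intersection of the corresponding subcomplexes of $C$. So the downward part is simplicial and flag, by the assumption on $X$. Hence $\D(X)$ is non-positively curved. A link in $\D(Y)$ is the join of the whole downward part with a full subcomplex of the upward part, which gives the last assertion.

Parallel edges have the same label and the same upward direction. So hyperplanes are embedded and two-sided. Let $\Delta_v$ be the set of neighbours of $v$ in $\Delta$. To an edge with label $v$ and lower endpoint $(\La,C)$, assign the $\Delta_v$-component containing $C$. Parallel edges are assigned the same component, so each hyperplane has an associated component $V$. If the hyperplane is dual to a downward edge at $(\La,C)$, then this edge corresponds to the connected set $C\cap V$. There is at most one upward edge with label $v$ at a vertex, and if there is one then no downward edge has label $v$. So no hyperplane self-osculates.

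Finally, suppose two crossing hyperplanes have labels $u,v$ and associated components $U,V$. Then $u,v$ are adjacent in $\Delta$ and $U\cap V\neq\emptyset$. Suppose both are dual to edges at $(\La,C)$. If at least one edge is upward, the edges span a square. If both are downward, then $C,U,V$ intersect pairwise. So $C\cap U$ meets $C\cap V$, and again the edges span a square. Thus no two hyperplanes inter-osculate.
\end{proof}

\subsection{The corresponding quotient of $W$}
Let $N\lhd W$ be good of finite index. For $\La\subset\Ga$, let $N^+_\La$ be the normal closure in $W_\La$ of the subgroups $N\cap W_{\La'}$, over all cliques $\La'\subset\La$. Put $N^+=N^+_\Ga$.

\begin{lem}\label{clique quotient}
The subgroup $N^+$ is good. In $Q=W/N^+$, the group $Q_\La$ is finite for each clique $\La$. If $u\neq v$ are not adjacent in $\Delta$, then
\[
Q=Q_{\Ga\setminus\{u\}}*_{Q_{\Ga\setminus\{u,v\}}}Q_{\Ga\setminus\{v\}}.
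\]
\end{lem}

\begin{proof}
Write $Q(\La)=W_\La/N^+_\La$. We show by induction on $|\La|$ that $N^+_\La$ is good, and that $Q(\La')\to Q(\La)$ is injective for $\La'\subset\La$. If $\La$ is a clique, then $N^+_\La=N\cap W_\La$ and both statements hold.

Otherwise take any distinct $u,v\in\La$ which are not adjacent in $\Delta$. No clique contains both. By induction, $Q(\La)$ is therefore the amalgam of $Q(\La\setminus\{u\})$ and $Q(\La\setminus\{v\})$ over $Q(\La\setminus\{u,v\})$, and $N^+_\La$ is good by Proposition \ref{amalgam}. Injectivity is clear if $\La'$ omits $u$ or $v$. If it contains both, then $Q(\La')$ is the analogous amalgam. By (G1), each of its two factors meets $Q(\La\setminus\{u,v\})$ exactly in $Q(\La'\setminus\{u,v\})$. So reduced forms remain reduced, and the map is injective. The lemma follows.
\end{proof}

\section{Choice of the labelling}\label{sec_labels}
In this section $X$ is compact and directly special, $G=\pi_1X$, and $P_1,\dots,P_n$ is a malnormal collection of non-trivial convex subgroups. Choose a $P_i$-cocompact convex subcomplex of $\tilde X$ for each $i$, and call their translates \emph{cores}. By malnormality, the stabilizer of a core is the corresponding conjugate of $P_i$. It contains the centralizer of each of its non-trivial elements, and it meets the stabilizer of any other core trivially.

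\subsection{Overlaps with cores}
We call the labelling of $X$ by its own hyperplanes the \emph{coarse labelling}, and use it throughout this subsection. Let $Z\subset\tilde X$ be an $A$-component containing a vertex $x$. Its stabilizer is $G_Z=G\cap xW_Ax^{-1}$, and $Z/G_Z$ embeds in $X$. Let $Z^\perp$ be the $\lk(A)$-component through $x$. Then $G_Z$ commutes with $G_{Z^\perp}$. We call $Z$ a \emph{factor} if $Z^\perp$ is infinite. A factor is \emph{peripheral} if $G_Z$ stabilizes a core.

\begin{lem}\label{overlap}
There is $D\ge1$ such that the following hold for every core $Y$.
\begin{enumerate}
\item At most $D$ hyperplanes cross both $Y$ and any given other core.
\item At most $D$ hyperplanes cross both $Y$ and any given non-peripheral factor.
\item If more than $D$ hyperplanes cross both $Y$ and a hyperplane $k$, then the carrier of $k$ is at distance at most $D$ from $Y$.
\end{enumerate}
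\end{lem}

\begin{proof}
The cores, components and carriers form a family in $\tilde X$. Let $m$ bound the number of $\stab_G(Y')$-orbits of vertices in a member $Y'$. Take $D$ larger than $m^2$ and than the number of vertices of $X$.

Suppose more than $D$ hyperplanes cross both $Y$ and a member $Y'$. Take $y,y',E,\Pi$ as in Lemma \ref{bridge}. Then $|\Pi|>m^2$. So there are distinct $w,w'\in\Pi$ such that $yw,yw'$ lie in one $\stab_G(Y)$-orbit and $y'w,y'w'$ lie in one $\stab_G(Y')$-orbit. As $W$ acts freely on itself and $y^{-1}y'$ commutes with $w'w^{-1}$, we get
\[
1\neq g=yw'w^{-1}y^{-1}=y'w'w^{-1}y'^{-1}\in\stab_G(Y)\cap\stab_G(Y').
\]
This proves (1). If $Y'=Z$ is a factor, then the non-trivial group $G_{Z^\perp}$ centralizes $g$, so it stabilizes $Y$. Since $G_Z$ centralizes $G_{Z^\perp}$, it also stabilizes $Y$. This proves (2).

For (3), let $Z'$ be the $E$-component through $y$. Then $G_{Z'}$ centralizes $g$, so $G_{Z'}y\subset Y$. Every vertex of $Z'$ is within $D$ of this orbit, and $y'\in Z'$.
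\end{proof}

\subsection{The fine labelling}
Let $\cZ$ be a family of convex subcomplexes of $\tilde X$ which includes all cubes. Two hyperplanes are \emph{related} if both cross one member of $\cZ$.

For a finite index subgroup $G_1\lhd G$, we label $X_1=\tilde X/G_1$ by its hyperplanes. This is the \emph{fine labelling}, and from now on $\Ga$ is its graph. Let $\Delta$ be the graph in which distinct fine labels are adjacent if they have related representatives in $\tilde X$. It contains $\Ga$.

\begin{lem}\label{fine}
Given $L$, every sufficiently deep finite index $G_1\lhd G$ has the following properties.
\begin{enumerate}
\item If a path in $\tilde X$ has length at most $L$ and its fine labels lie in a clique, then any two hyperplanes dual to it are related.
\item Each core is a component for the fine labelling.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h,h'$ be unrelated hyperplanes. There are finitely many $\stab(h)$-orbits of members $Z\in\cZ$ crossed by $h$. For each of them there are finitely many $\stab(Z)$-orbits of hyperplanes crossing $Z$. So the set of $g\in G$ such that $h$ is related to $gh'$ is a finite union of sets $\stab(h)\stab(Z)\,a\stab(h')$. This set omits $1$, and it is closed by Theorem \ref{separability}. Hence it is disjoint from all sufficiently deep $G_1$. For such $G_1$, the labels of $h$ and $h'$ are distinct and not adjacent in $\Delta$. There are finitely many $G$-orbits of paths of length at most $L$, so (1) follows.

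Now let $Y$ be a core, and let $h$ be dual to an edge with exactly one endpoint in $Y$. Then $h$ does not cross $Y$. The set of $g$ such that $gh$ crosses $Y$ is a finite union of sets $\stab(Y)\,a\stab(h)$. So for deep $G_1$ the label of $h$ does not occur in $Y$. There are finitely many orbits of such pairs $(Y,h)$, which gives (2).
\end{proof}

A \emph{nested sequence} on a geodesic is a sequence of pairwise disjoint dual hyperplanes, listed in the order in which the geodesic meets them. A convex set crossed by the first and last is crossed by all of them. Let $d=\dim X$. By Dilworth's theorem, a geodesic of length $dm$ has a nested sequence of length $m$.

\subsection{Special quotients}

\begin{proof}[Proof of Theorem \ref{special quotient}]
Subdivide the complex and discard the trivial $P_i$, so that we are in the setting above. Let $\cZ$ consist of the cores and the cubes. Put $m=6D+3$ and $L=dm+1$, and choose $G_1$ by Lemma \ref{fine} inside the given finite index subgroup.

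We claim that if $1\ne g\in G_1$ stabilizes a fine component whose type is a clique, then $g$ stabilizes a core. By \cite{haglund}, $g$ has a combinatorial axis in this component. Say that a core is \emph{present} on a segment of the axis if it is crossed by a nested sequence of length $m$ on that segment. By Lemma \ref{fine} (1), some core is present on each segment of length $dm$.

Suppose distinct cores $Y,Y'$ are present on one segment of length $L$, with nested sequences $h_1,\dots,h_m$ and $k_1,\dots,k_m$. Let $D<i,j\le m-D$, and suppose that $h_i$ and $k_j$ are equal or disjoint. By symmetry, assume that $h_i$ does not come after $k_j$. Then $h_1$ and $k_m$ are disjoint and related, so they cross a common core. This core is crossed by $h_1,\dots,h_i$ and by $k_j,\dots,k_m$. By Lemma \ref{overlap} (1) it equals both $Y$ and $Y'$, a contradiction.

So $h_i$ crosses $k_j$ for all $D<i,j\le m-D$. At most $D$ of these $k_j$ cross $Y$. Of the remaining ones, at least $(m-3D)/2>D+1$ have $Y$ on the same side. The farthest of these from $Y$ is separated from $Y$ by more than $D$ hyperplanes. It also crosses more than $D$ of the $h_i$, which contradicts Lemma \ref{overlap} (3). Thus the same unique core is present on every segment of length $dm$. It is preserved by $g$, which proves the claim.

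Apply Theorem \ref{connected} to $X$ and to all fine components of $X_1$. We obtain a finite regular cover $X_0\to X$ which factors through $X_1$ and which, with the fine labelling, satisfies the assumption of Proposition \ref{collapse}. Put $G_0=\pi_1X_0$. The kernel of $G_0\to\pi_1\D(X_0)$ is generated by the elements which stabilize a fine component whose type is a clique. Each core is such a component, because its labels form a clique. Together with the claim, this shows that the kernel is generated by the subgroups $G_0\cap gP_ig^{-1}$ with $g\in G$. Therefore $\pi_1\D(X_0)$ has finite index in $G/\ncl{P_1\cap G_0,\dots,P_n\cap G_0}$.
\end{proof}

\section{The relatively hyperbolic quotient}\label{sec_relhyp}

\subsection{Collapsing the non-peripheral factors}
To prove Theorem \ref{relatively hyperbolic quotient}, we may replace $G$ by a finite index subgroup, and the $P_i$ by its intersections with their conjugates, one for each double coset. So we work in the setting of Section \ref{sec_labels}.

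Let $\cZ$ consist of the non-peripheral factors and the cubes. Choose $G_1$ by Lemma \ref{fine} with $L=d(D+1)$. In this section $W$ is the Coxeter group of the fine labelling, and components are fine unless stated otherwise. Thus $G_1\le W$ and $\tilde X\subset W$.

Let $\Y$ contain $\tilde X$. By Theorems \ref{separability} and \ref{good exists}, there is a good $N\lhd W$ of finite index with $N\cap\stab_W(\tilde X)\le G_1$. Put
\[
G_0=N\cap G_1,\qquad X_0=\tilde X/G_0,\qquad\bar G=\pi_1\D(X_0).
\]
The components of $X_0$ are blocks of $W/N$, so Proposition \ref{collapse} applies as in the proof of Theorem \ref{connected}. Hence $\bar G$ is a compact special quotient of $G_0$. In particular it is torsion free.

\begin{lem}\label{injective}
For each core $Y$, the group $\stab_{G_0}(Y)$ maps injectively onto a convex subgroup of $\bar G$.
\end{lem}

\begin{proof}
Suppose $Y$ contains a geodesic of length $L$ with labels in a clique. It has a nested sequence of length $D+1$, whose first and last terms are related. So a non-peripheral factor is crossed by the whole sequence, contradicting Lemma \ref{overlap} (2).

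Thus all components in $Y$ whose type is a clique are finite, and have trivial stabilizers. The image $Y_0$ of $Y$ is a component of $X_0$, and Proposition \ref{collapse} gives $\pi_1\D(Y_0)=\pi_1Y_0$. The lemma follows because $\D(Y_0)$ is locally convex in $\D(X_0)$.
\end{proof}

Let $Q=W/N^+$ be as in Lemma \ref{clique quotient}, and put $\bar X=\tilde X/(N^+\cap G_0)$. By (\ref{embedding}) its vertex set is a block of $Q$. By (G1), its components are its non-empty intersections with cosets. If $u\neq v$ are not adjacent in $\Delta$, let $T_{uv}$ be the Bass--Serre tree of the splitting in Lemma \ref{clique quotient}.

If the type $\La$ of a component $C\subset\bar X$ contains such a pair $u,v$, then $C$ is a tree of spaces over the subtree $T_{uv}(C)$. Its vertex and edge spaces are components of types $\La\setminus\{u\}$, $\La\setminus\{v\}$ and $\La\setminus\{u,v\}$. By induction on $|\La|$, the group $\pi_1\bar X$ is normally generated by the fundamental groups of components whose type is a clique. These components map isomorphically to components of $X_0$, since $N^+\cap W_\La=N\cap W_\La$ for cliques. By Proposition \ref{collapse} we conclude that
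\[
\bar G=G_0/(N^+\cap G_0)\le Q.
\]
So $\bar G$ is the deck group of $\bar X\to X_0$.

\subsection{Parallel components}

\begin{lem}\label{parallel}
Let $\A\le\bar G$ be a non-trivial abelian subgroup. Among all components of $\bar X$ which are stabilized by a non-trivial element of $\A$, let $C$ be one whose type $A$ has least cardinality. Let $1\ne p\in\A$ stabilize $C$.
\begin{enumerate}
\item The set $A$ is not a clique, and $\stab_\A(C)$ is cyclic.
\item If $p$ stabilizes a component $C'$ of type $\La'$, then $A\subset\La'$, and there is a path in $\bar X$ from $C$ to $C'$ with labels in $\lk(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
The element $p$ has infinite order and lies in a conjugate of $Q_A$. So $A$ is not a clique. Let $u,v\in A$ be distinct and not adjacent in $\Delta$. If a non-trivial element of $\stab_\A(C)$ were elliptic on $T_{uv}$, it would fix a vertex $o$ of $T_{uv}(C)$. It would then stabilize the component $C\cap o$, which has smaller type. Thus $\stab_\A(C)$ acts freely on $T_{uv}$. Being abelian, it is cyclic. This proves (1).

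Let $\hat C,\hat C'$ be the cosets of types $A,\La'$ which contain $C,C'$, and let $(E,R)$ be a bridge from $\hat C$ to $\hat C'$. Put $B=A\cap\La'\cap\lk(E)$. By (G3)(a), some coset of type $E$ meets both $\hat C$ and $\hat C'$, and every such coset meets $R$ and hence lies in $R$. As $p$ permutes these cosets, $pR=R$.

For every pair $u,v$ as above, the axis of $p$ lies in $T_{uv}(\hat C)\cap T_{uv}(\hat C')$. An edge of the axis is a coset of type $\Ga\setminus\{u,v\}$ meeting $\hat C$ and $\hat C'$. So $u,v\notin E$ by (G3)(b). It follows that $E\cap A$ is a clique, and $Q_{E\cap A}$ is finite.

Apply (G3)(a) to the block $\bar X$. We obtain $x\in C\cap R$ and $x'\in C'$ in one $E$-component of $\bar X$. The element $p$ stabilizes
\[
\hat C\cap R=x\,(Q_{E\cap A}\times Q_B).
\]
So a non-trivial power of $p$ stabilizes the $B$-component through $x$. By minimality, $B=A$. Hence $A\subset\La'$ and $E\subset\lk(A)$. A path from $x$ to $x'$ in their $E$-component proves (2).
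\end{proof}

\begin{proof}[Proof of Theorem \ref{relatively hyperbolic quotient}]
We have proved (1) and (2). Let $\mathcal P$ consist of the images in $\bar G$ of the groups $\stab_{G_0}(Y)$, with one core $Y$ from each $G_0$-orbit. They are convex by Lemma \ref{injective}. We verify the other assumptions of Theorem \ref{criterion}.

\emph{Malnormality.} The left cosets of members of $\mathcal P$ correspond to the $\pi_1\bar X$-orbits of cores. Suppose $1\ne q\in\bar G$ fixes the orbits of two cores $Y,Y'$. Then $q$ stabilizes their images in $\bar X$, which are components by Lemma \ref{fine} (2). Apply Lemma \ref{parallel} to $\A=\langle q\rangle$. The types of both images contain $A$, and $C$ is joined to each image by a path with labels in $\lk(A)$.

Lift $C$ to an $A$-component $\tilde C\subset\tilde X$. It is infinite, since $C$ is. Lift the two paths so that they start in $\tilde C$. They end in $\pi_1\bar X$-translates of $Y$ and $Y'$. The $A$-components through their endpoints lie in these translates, and are parallel to $\tilde C$. So infinitely many hyperplanes cross both translates. By Lemma \ref{overlap} (1) the translates coincide, and $Y,Y'$ lie in the same orbit. Hence $\mathcal P$ is malnormal.

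\emph{Abelian subgroups.} Abelian subgroups of $\bar G$ are finitely generated and free abelian. By malnormality it suffices to consider $\A\cong\Z^2$. Take $C,A,p$ as in Lemma \ref{parallel}, and let $M$ be the $(A\cup\lk(A))$-component of $\bar X$ containing $C$. For $q\in\A$, the element $p$ stabilizes $qC$, so $qC\subset M$ by Lemma \ref{parallel} (2). Thus $\A$ stabilizes $M$. By Lemma \ref{parallel} (1), there are infinitely many distinct $qC$.

A lift of $M$ to $\tilde X$ is a product $\tilde M=Z_1\times Z_2$, where $Z_1$ is a lift of $C$ and $Z_2$ is a $\lk(A)$-component. Both are infinite. By minimality of $A$, every label of $A$ occurs in $Z_1$.

Let $A'$ be the set of coarse labels occurring in $Z_1$, and let $Z$ be the coarse $A'$-component containing $Z_1$. Every hyperplane of $Z_1$ crosses every hyperplane of $Z_2$. So $Z^\perp$ contains $Z_2$, and $Z$ is a factor. If $Z$ were non-peripheral, all hyperplanes of $Z_1$ would be related and $A$ would be a clique. Hence $G_Z$ lies in the stabilizer $P$ of a core.

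In particular the non-trivial group $\stab_{G_0}(Z_1)$ lies in $P$. So does $\stab_{G_0}(Z_2)$, which centralizes it. Their product acts cocompactly on $\tilde M$, so it has finite index in $\stab_{G_0}(\tilde M)$. By malnormality of $P$, we have $\stab_{G_0}(\tilde M)\le P$. The image of $\stab_{G_0}(\tilde M)$ is $\stab_{\bar G}(M)$, which contains $\A$. Thus $\A$ is conjugate into a member of $\mathcal P$, and Theorem \ref{criterion} gives (3).
\end{proof}

\subsection{Prescribing finite index subgroups}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{relatively hyperbolic quotient} to the infinite $P_i$. For these, let $g_{ij}$ be representatives of the double cosets $G_0\backslash G/P_i$, and put $R_{ij}=G_0\cap g_{ij}P_ig_{ij}^{-1}$. By Theorem \ref{relative commanding}, $\bar G$ commands the images of the $R_{ij}$. Since the $R_{ij}$ inject, taking preimages shows that $G_0$ commands the $R_{ij}$. Let $\dot R_{ij}\le R_{ij}$ be the resulting finite index subgroups. For infinite $P_i$, put
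\[
\dot P_i=\bigcap_jg_{ij}^{-1}\dot R_{ij}g_{ij}.
\]
For finite $P_i$, put $\dot P_i=1$.

Let $P'_i\lhd P_i$ have finite index and lie in $\dot P_i$. There is a finite index $G''\lhd G_0$ with $G''\cap R_{ij}=g_{ij}P'_ig_{ij}^{-1}$ for all $i,j$. Since $G''\lhd G_0$ and $P'_i\lhd P_i$, it follows that
\[
G''\cap gP_ig^{-1}=gP'_ig^{-1}\qquad\text{for all }g\in G.
\]
This also holds for finite $P_i$, because $G_0$ is torsion free. Therefore the finite index normal subgroup $G'=\bigcap_{g\in G}g^{-1}G''g$ satisfies $G'\cap P_i=P'_i$ for every $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{graph of groups}]
Write a non-trivial element in reduced form. By Theorem \ref{separability}, edge groups and the trivial subgroup are separable in the vertex groups $G_v$. So there are finite index subgroups $N_v\lhd G_v$ such that each syllable which is required to lie outside an edge group, or to be non-trivial, keeps this property modulo $N_v$.

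For each edge group $G_e$, choose a finite index $G'_e\lhd G_e$ which, at both ends of $e$, lies in $N_v$ and in the subgroup supplied by Theorem \ref{main}. That theorem gives finite index subgroups $G'_v\lhd G_v$ meeting each incident $G_e$ in $G'_e$. The subgroups $G'_v\cap N_v$ have the same property. Dividing by them gives a homomorphism to the fundamental group of a finite graph of finite groups, in which our element still has a non-trivial reduced form. This group is virtually free, hence residually finite.
\end{proof}

\end{document}
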